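# Algebraic solutions of second order equations: uniform boundedness and Zannier's question

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Fuchsian differential equations of order two without apparent singularities. We show that, for given exponents, the order of a finite differential Galois group is bounded by a polynomial in the degree of the field of definition, independently of the singular points and the accessory parameters. From this we determine the families with given exponents, in any number of parameters, in which the equations with algebraic solutions are Zariski dense. They are the dihedral families cut out by rational linear equations on periods.

## 1 Introduction

Suppose that the generic member of a family of linear differential equations has a transcendental solution. Zannier [Za14] asked for a description of the members whose solutions are all algebraic. Feng and Wibmer [FW22, Corollary B2], building on work of Hrushovski, placed these members in an ad×Jac-closed set. Such a set has a Zariski dense complement, but it is often Zariski dense itself. This leaves the following question.

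*In which families are the equations with algebraic solutions Zariski dense?*

We answer it in the setting of Schwarz, Fuchs and Klein. The answer rests on a uniform boundedness theorem for differential Galois groups, analogous to Merel's theorem on torsion points of elliptic curves.

Let $y''=ry$, with $r\in\mathbb C(x)$, be Fuchsian, and let $w$ be a quotient of two independent solutions. We call a point of $\mathbb P^1$ *singular* if $w$ is not a local isomorphism to $\mathbb P^1$ there. Its *exponent* is the difference of the two local exponents. A singular point is *apparent* if $w$ is meromorphic there. If all solutions are algebraic and no singular point is apparent, the exponents can be taken in $\mathbb Q_{>0}\smallsetminus\mathbb Z$.

**Theorem A** (Theorem 3.4). *Given $n\ge3$ and $B$, there are constants $c,\kappa$ with the following property. Let $y''=ry$ be defined over a number field of degree $d$. Assume that it has $n$ singular points, none of them apparent, and that the exponents are at most $B$ and have common denominator $q$. If the differential Galois group $G$ is finite, then*
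$$|G|\le c\,q\,(d\log 2q)^{\kappa}.$$

The height of the equation does not appear in this bound.

For $\theta\in(\mathbb Q_{>0}\smallsetminus\mathbb Z)^n$, let $\mathcal F(\theta)$ be the space of equations with $n$ labelled singular points of exponents $\theta_1,\dots,\theta_n$, up to Möbius transformations of $x$. It is a variety over $\mathbb Q$ of dimension $2n-6$.

**Corollary A1.** *For every $d$, only finitely many points of $\mathcal F(\theta)$ of degree at most $d$ have a basis of algebraic solutions.*

An equation is *dihedral* if one can choose $w=\exp\int\omega$, where $\omega$ is an anti-invariant differential on a double cover of $\mathbb P^1$. Roughly speaking, a subvariety of $\mathcal F(\theta)$ is *special* if its general member is dihedral and it is defined, near a point with rational periods, by affine linear equations over $\mathbb Q$ in the periods of $\omega/2\pi i$. See Definition 4.1.

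**Theorem B** (Theorem 5.3). *An irreducible subvariety of $\mathcal F(\theta)_{\mathbb C}$ of positive dimension contains a Zariski dense set of equations with a basis of algebraic solutions if and only if it is special. Special subvarieties have even dimension.*

So for a family that is not special, the ad×Jac-closed set of [FW22, Corollary B2] can be replaced by a proper Zariski closed set. This applies to every irreducible subvariety of odd dimension.

Both theorems are derived from a height bound for Belyi maps.

**Theorem C** (Theorem 2.4). *Let $(C,x_1,\dots,x_s)$ be a smooth projective marked curve of genus $g$ over a number field of degree $d$, with $2g-2+s>0$. Let $f$ be a nonconstant function on $C$ whose zeros, poles and ramification points are all marked, and assume that $f(x_i)\in\{0,1,\infty\}$ for all $i$. Then the marked curve has height at most*
$$c(g,s)\,\big(d\log(2\deg f)\big)^{3g-1+s}.$$

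Let us compare these results with earlier work. Baldassarri and Dwork [BD79] reduced the dihedral case to a torsion problem on a Jacobian. The general bounds for torsion points then give a bound for $|G|$ that grows with the height of the equation. For Lamé equations the Jacobian is an elliptic curve, so Merel's theorem applies. These equations and their Belyi maps are studied in [BW04] and [LZ06]. For Jacobians of higher dimension no analogue of Merel's theorem is known.

For curves in $\mathcal F(\theta)$, Theorem B follows from the work of Masser and Zannier [MZ20] and Schmidt [Sc19]. In higher dimension, let $e$ be the relative dimension of the abelian scheme in which the torsion problem takes place. The relative Manin–Mumford theorem of Gao and Habegger [GH23] excludes density for families of dimension less than $e$. Theorem B shows that the true threshold is $2e$. In dimensions strictly between $e$ and $2e$ the torsion loci have positive dimension, so the torsion condition alone cannot bound heights. Theorem B can also be read as a version, for differentials of the third kind, of the André–Oort problem of Klingler and Lerer [KL22]. For arbitrary Belyi maps, Javanpeykar [Ja14] bounds the height by a polynomial in $\deg f$. Our applications need the logarithm in Theorem C.

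We do not settle Zannier's question in general. Higher order and apparent singularities are not treated, and Theorem B needs fixed exponents. Allowing apparent singularities in Theorem A would prove the torsion conjecture for hyperelliptic Jacobians (Remark 3.5).

The paper is organized as follows. In Section 2 we prove Theorem C. The height is a sum of local terms that measure how small $df/f$ becomes on the components of the stable reduction. A priori, every prime up to $\deg f$ can contribute. We show that a large prime contributes only if it divides a nonzero slope of $\log|f|$ on the reduction graph, and that these slopes come from a short list of integers at the places that matter. Section 3 deduces Theorem A. Section 4 collects what we need about periods. In Section 5 we prove Theorem B by the method of Pila and Zannier [PZ08], with Theorem A supplying large Galois orbits.

**Notation and conventions.** Absolute values on a number field $K$ extend the usual ones on $\mathbb Q$, and $w_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. The letter $c$ stands for positive constants that may change from line to line. "Definable" refers to the o-minimal structure $\mathbb R_{\mathrm{an},\exp}$.

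## 2 Heights of Belyi maps

In this section the following data are fixed:

- $(C,x_1,\dots,x_s)$ and $f$ are as in Theorem C, over a number field $K$ of degree $d$;
- $\chi=2g-2+s$, $D=\deg f$ and $\omega=df/f$;
- $k_i$ is the ramification index of $f$ at $x_i$ if $f(x_i)=1$, and $k_i=0$ otherwise.

Constants depend only on $g$ and $s$. After an extension of bounded degree, we may assume that the marked curve has a stable model over $\mathcal O_K$.

As a section of $\mathcal K=\Omega^1_C(\sum x_i)$, the form $\omega$ has divisor $\sum k_ix_i$. Hence $\sum k_i=\chi$, and there are only finitely many possibilities for $(k_i)$.

### 2.1 A local decomposition of the height

Extend $\mathcal K$ to the logarithmic dualizing sheaf of the universal stable curve. The Deligne pairing $\mathcal L=\langle\mathcal K,\mathcal K\rangle$ is a line bundle on $\overline{\mathcal M}_{g,s}$ whose class is ample on the coarse space [Co93]. Fix a continuous hermitian metric on it. The *height* $h$ of the marked curve is the normalized arithmetic degree of the pullback of $\mathcal L$ to $\operatorname{Spec}\mathcal O_K$. It is a Weil height for an ample class, and we scale the metric so that $h\ge1$.

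Let $\lambda_v\ge0$ be the local heights for the boundary divisor of $\overline{\mathcal M}_{g,s}$. By ampleness there is a constant $c_1$ with
$$\sum_v w_v\lambda_v\le c_1h. \tag{1}$$

Let $v$ be a finite place above $p$, with ramification index $e_v\le d$. Let $\Gamma_v$ be the dual graph of the geometric special fibre, viewed as a skeleton of the analytic curve $C_{\mathbb C_p}$ (see [BPR13]). Its edge lengths lie in $\frac{\log p}{e_v}\mathbb Z$, and their sum is $\lambda_v$.

The model of $\mathcal K$ defines a norm, and we put
$$\psi=-\log\|\omega\|\ \text{ on }\Gamma_v,\qquad \delta_v=\max\psi .$$
An edge corresponds to an annulus with a coordinate $u$. On it we have
$$\omega=\sum_{j\in\mathbb Z}\alpha_ju^j\,\frac{du}{u},\qquad \|\omega\|=\max_j|\alpha_ju^j|. \tag{2}$$
Since $\omega$ has no zero on the annulus, one term dominates throughout. So $\psi$ is affine on the edge, with integer slope.

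At a vertex $\eta$ we have $\psi(\eta)\in\frac{\log p}{e_v}\mathbb Z$. Moreover $\psi(\eta)\ge0$, because $f$ can be scaled to be a unit along the component $C_\eta$. Let $\chi_\eta\ge1$ be the degree of $\mathcal K$ on $C_\eta$, so that $\sum\chi_\eta=\chi$. Counting the zeros of the rescaled reduction of $\omega$ on $C_\eta$ gives
$$\sum(\text{outgoing slopes of $\psi$ at }\eta)+\sum_{x_i\text{ reducing to }C_\eta}k_i=\chi_\eta. \tag{3}$$

The next lemma is an arithmetic form of the triviality of $\mathcal L$ on strata of differentials with a simple pole (compare [Ch19]).

**Lemma 2.1.** *We have*
$$h\le\chi\sum_{v\nmid\infty}w_v\delta_v+c\sum_{v\mid\infty}w_v(\lambda_v+1).$$

*Proof.* The form $\omega$ identifies $\mathcal O(\sum k_ix_i)$ with $\mathcal K$. So it identifies the fibre of $\mathcal L$ with $\bigotimes_i(x_i^*\mathcal K)^{\otimes k_i}$, which is trivialized by the residue maps. We obtain a nonzero element $\sigma(\omega)$ of this fibre. It satisfies $\sigma(t\omega)=t^\chi\sigma(\omega)$, and
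$$h=-\sum_vw_v\log\|\sigma(\omega)\|_v .$$

On the stable model, the residue maps still trivialize $x_i^*\mathcal K$. The divisor of $\omega$ there is the closure of $\sum k_ix_i$ plus a vertical divisor, whose multiplicities are given by $\psi$. Hence for finite $v$
$$-\log\|\sigma(\omega)\|_v=\sum_\eta\chi_\eta\psi(\eta)\le\chi\delta_v .$$

For the infinite places, let $\mathcal P\subseteq\mathcal M_{g,s}$ be the closed locus where $\mathcal K\cong\mathcal O(\sum k_ix_i)$. Say $x_1$ is a zero of $f$. On $\mathcal P$ there is a unique form $\omega_1$ with divisor $\sum k_ix_i$ and residue $1$ at $x_1$. The section $\sigma(\omega_1)$ is regular and nowhere zero on $\mathcal P$, so $|\log\|\sigma(\omega_1)\|_v|\le c(\lambda_v+1)$. Our $\omega$ is a nonzero integer multiple of $\omega_1$, so $\|\sigma(\omega)\|_v\ge\|\sigma(\omega_1)\|_v$. ∎

### 2.2 The infinite places

We use extremal length, in the spirit of the systole inequality of Mondello and Panov [MP19].

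**Lemma 2.2.** *For $v\mid\infty$ we have $\lambda_v\le c\log 2D$.*

*Proof.* Call a loop in $C(\mathbb C)\smallsetminus\{x_1,\dots,x_s\}$ *essential* if it cannot be deformed into a disc containing at most one marked point. Plumbing coordinates show that, if $\lambda_v$ is large, there is an annulus with essential core and modulus at least $\lambda_v/c$. It is therefore enough to find a conformal metric of area at most $c\log 2D$ in which all essential loops have length at least $1/3$.

Give the complement of the zeros and poles of $f$ the flat metric $|\omega|$. Let $Z\ne\emptyset$ be the set of marked points above $1$, and let $\varrho$ be the distance to $Z$. The cone angles at $Z$ add up to $2\pi\chi$, so $\{\varrho\le R\}$ has area at most $\pi\chi R^2$. Consider the metric equal to $|\omega|/\max(\varrho,1)$ on $\{\varrho\le4\pi D\}$ and to zero elsewhere. Its area is at most $c\log2D$.

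The complement of the graph $\Lambda=\{|f|=1\}$ is a union of discs, each with one marked point. So $\Lambda$ is connected, and an essential loop meets it in some point $y$. Since $\Lambda$ has flat length $2\pi D$, we have $R:=\varrho(y)\le2\pi D$.

Suppose that $R\le2$. The set $\{\varrho<\pi\}$ is a disjoint union of discs, each with one marked point, so the loop must leave it. Its length in the new metric is then at least $(\pi-2)/\pi>1/3$.

Suppose that $R>2$. We claim that the loop has flat length at least $R$. Otherwise it lifts to a path from $0$ to some $t$ in the flat disc of radius $R$ developed around $y$, with coordinate $\log(f/f(y))$. Then $t\in2\pi i\mathbb Z$, and $t\neq0$ because the loop is essential. The segment $[0,t]$ maps to a closed curve in $\Lambda$ that avoids $Z$. This curve is a connected component of $\Lambda$, which is impossible since $\Lambda$ is connected and contains $Z$. This proves the claim.

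On the initial piece of the loop of flat length $R$ we have $\varrho\le2R$. So the new length is at least $1/2$. ∎

### 2.3 The finite places

Fix a finite place $v\mid p$. The function $\log|f|$ is affine on each edge of $\Gamma_v$. Its slope is the integer $\alpha_0$ in (2). By the *currents* at $v$ we mean these slopes together with the orders of the zeros and poles of $f$.

The slope formula [BPR13] says that the Laplacian of $\log|f|$ is, up to sign, the retraction of $\operatorname{div}f$ to $\Gamma_v$. This has two consequences.

- All currents lie in $[-D,D]$.
- Given the orders of $f$ at the $x_i$, the currents depend only on the marked graph and on the ratios of its edge lengths.

Let $\gamma_v$ be the maximum of $-\log|a|_v$ over the nonzero currents $a$. Then $0\le\gamma_v\le\log D$.

**Proposition 2.3.** *We have* $\displaystyle\delta_v\le\gamma_v+\chi^2(\chi+1)\frac{\log p}{p}$.

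*Proof.* We may assume that $\delta_v>\gamma_v$. There are at most $\chi$ vertices, and $\psi$ attains its maximum at one of them. So there is an interval $(t_0,t_1)\subseteq(\gamma_v,\delta_v)$ that contains no value of $\psi$ at a vertex and satisfies
$$t_1-t_0\ge(\delta_v-\gamma_v)/\chi .$$
Let $\Gamma'$ be a connected component of $\{\psi>t_0\}$. Fix $t\in(t_0,t_1)\cap\mathbb Q\log p$. Let $U'\supseteq U$ be the preimages of $\Gamma'$ and of $\Gamma'\cap\{\psi\ge t\}$ under the retraction onto $\Gamma_v$.

A residue of $\omega$ is at most $\|\omega\|$ in absolute value. As $\psi>\gamma_v$ on $\Gamma'$, the current on every edge that meets $\Gamma'$ vanishes, and $f$ has no zero or pole on $U'$. In particular $U$ is not the whole curve, so it is an affinoid.

Each boundary point of $U$ lies on an edge $e$ along which $\psi$ decreases outwards, with slope $-k_e\le-1$. Summing (3) over the vertices of $\Gamma'$ gives
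$$\sum_e k_e<\sum_{x_i\in U}k_i\le\chi. \tag{4}$$
In particular, $U$ contains a marked point where $f=1$.

Since all the relevant currents vanish, $|f|=1$ on $U'$. For each vertex $\eta$ of $\Gamma'$, the reduction of $f$ on $C_\eta$ has no zeros or poles, so it is constant. On each annulus the constant term of $f$ strictly dominates, and it reduces to the constants at the adjacent vertices. By connectedness, $|f-1|<1$ on $U'$.

Hence $F=\log f$ is an analytic function on $U'$ with $dF=\omega$. It vanishes to order $k_i$ at each $x_i\in U$. This is where we use that $f$ is a Belyi map.

The number of zeros of $F$ in $U$ is the sum of the outward slopes $j_e$ of $\log|F|$ at the boundary points. By (4), there is an edge with $j:=j_e>k:=k_e$. Choose the coordinate $u$ on it so that $|u|$ increases outwards. Then $\alpha_ku^k$ is the dominant term in (2), and $F$ is a constant plus $\sum_{l\ne0}\alpha_lu^l/l$. At the boundary point of $U$ we therefore have
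$$|\alpha_ju^j/j|\ge|\alpha_ku^k/k|\ge|\alpha_ku^k| .$$
The edge continues outwards for a length of at least $\ell=(t-t_0)/k$, and $|\alpha_ju^j|\le|\alpha_ku^k|$ all along it. Consequently
$$(j-k)\,\ell\le-\log|j|_v=\operatorname{ord}_p(j)\log p\le\frac{j}{p}\log p .$$
Since $j/(j-k)\le k+1$ and $k\le\chi$, this gives $t-t_0\le\chi(\chi+1)\frac{\log p}{p}$. Now let $t$ tend to $t_1$. ∎

### 2.4 Summing over the places

The first step below discards the places with a disproportionately long reduction graph. A similar device was used by Hindry and Silverman [HS88] for elliptic curves.

**Theorem 2.4.** *We have $h\le c\,(d\log2D)^{3g-1+s}$.*

*Proof.* Let $T$ be the set of finite places with $\delta_v>0$ and $\lambda_v\le2c_1\chi\delta_v$. By (1), the other finite places contribute at most $h/2$ to the sum $\chi\sum w_v\delta_v$. Lemmas 2.1 and 2.2 give
$$h\le2\chi\sum_{v\in T}w_v\delta_v+c\log2D .$$
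By Proposition 2.3, $\delta_v\le c\log 2D$ for all $v$. So if $m$ is the number of primes below places of $T$, then
$$h\le c\,(m+1)\log2D. \tag{5}$$

Let $v\in T$ lie above $p$. Then $\lambda_v\le c\log2D$. In units of $(\log p)/e_v$, the edge lengths of $\Gamma_v$ are thus positive integers bounded by $c\,d\log2D$. There are finitely many stable marked graphs, each with at most $3g-3+s$ edges. Hence all currents at all places of $T$ belong to one set of at most $c(d\log2D)^{3g-3+s}$ integers in $[-D,D]$.

Since $\delta_v>0$, we have $\delta_v\ge(\log p)/d$. If $p>\chi^2(\chi+1)d$, Proposition 2.3 forces $\gamma_v>0$. Then $p$ divides a nonzero integer of our set. Each such integer has at most $\log_2D$ prime factors. Therefore
$$m\le c\,d+c\,(d\log2D)^{3g-3+s}\log2D,$$
and the theorem follows from (5). ∎

## 3 Equations with finite monodromy

In this section $n\ge3$ and $\theta\in(\mathbb Q_{>0}\smallsetminus\mathbb Z)^n$. For an equation in $\mathcal F(\theta)$ we write $a_1,\dots,a_n$ for the singular points and $\overline G\subseteq\operatorname{PGL}_2(\mathbb C)$ for the monodromy group of $w$. By Schlesinger's theorem, the differential Galois group $G$ is finite exactly when $\overline G$ is, and then $|G|\le2|\overline G|$.

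### 3.1 Klein's reduction

The results of this subsection are classical (see [BD79]). Near $a_i$, a Möbius transform of $w$ is the $\theta_i$-th power of a local coordinate. So the local monodromy at $a_i$ is nontrivial, and $w$ tends to one of its fixed points. Put $\mu=2+\sum(\theta_i-1)$.

**Lemma 3.1.** *The group $\overline G$ does not fix two points of $\mathbb P^1$. For each $M$, only finitely many points of $\mathcal F(\theta)$ have $|\overline G|\le M$, and they are defined over $\overline{\mathbb Q}$.*

*Proof.* If $\overline G$ fixed $0$ and $\infty$, then $dw/w$ would be a rational differential on $\mathbb P^1$ with no zero and at least three poles. No such differential exists.

Let $\overline G$ be finite. It is not cyclic, so $\mathbb P^1\to\mathbb P^1/\overline G$ has three branch points. Composing $w$ with this map gives a rational function $\phi$ whose critical values, and whose values at the $a_i$, are among these three points. The Riemann–Hurwitz formula gives $\deg\phi=\mu|\overline G|/2$. There are finitely many Belyi maps of each degree, all defined over $\overline{\mathbb Q}$, and $\phi$ together with $\overline G$ determines the equation. ∎

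Apart from finitely many equations with group $A_4$, $S_4$ or $A_5$, a finite $\overline G$ is therefore dihedral.

### 3.2 Dihedral equations

Suppose that $\overline G$ preserves a pair of points, and choose $w$ so that the pair is $\{0,\infty\}$. Then $\omega=dw/w$ is an anti-invariant differential on a connected double cover $C\to\mathbb P^1$. The cover is branched at the $a_i$ with $i$ in some nonempty set $I$, and $\theta_i\in\frac12+\mathbb Z$ for these $i$. The local behaviour of $w$ gives the following.

(i) For $i\in I$, the form $\omega$ has order $2\theta_i-1$ at the point above $a_i$.

(ii) For $i\notin I$, it has simple poles with residues $\pm\theta_i$ above $a_i$.

(iii) It has no other zeros. Its other poles are simple, with residues $\pm1$.

Conversely, for an anti-invariant $\omega$ satisfying (i)–(iii), the Schwarzian derivative of $\exp\int\omega$ defines a point of $\mathcal F(\theta)$.

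Let $Z$ be the set of ramification points of $C\to\mathbb P^1$, let $P$ be the set of poles of $\omega$, and let $R$ be its residue divisor. We mark and label the points of $Z\cup P$. The genus $g$ and the number $s$ of marked points are determined by $\theta$ and $I$, and
$$2g-2+s=\sum_{i\in I}2\theta_i. \tag{6}$$
If $\overline G$ is finite then $P\neq\emptyset$, and we only keep the sets $I$ with this property.

Let $\mathcal D$ be the variety over $\mathbb Q$ that parametrizes these marked double covers together with $\omega$. Each of its components is finite over some $\mathcal M_{g,s}$, because $\omega$ is determined by its divisor and residues and the conditions on them are closed. The map $\mathcal D\to\mathcal F(\theta)$ has finite fibres, since by Lemma 3.1 the group $\overline G$ preserves at most three pairs of points.

**Definition 3.2.** A point of $\mathcal D$ is a *torsion point* if $N\omega$ is a logarithmic differential $df/f$ for some $N\ge1$. The least such $N$ is its *order*.

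Equivalently, all periods of $\omega$ on $C\smallsetminus P$ lie in $2\pi i\mathbb Q$. This happens exactly when $\overline G$ is finite, and then $|\overline G|=2N$. Galois conjugation preserves torsion points and their orders.

**Example 3.3.** For $\theta=(\frac12,\frac12,\frac12,\frac32)$ we obtain the Lamé equations of index one. Here $C$ is an elliptic curve and
$$\omega=\frac{\wp'(a)\,dz}{\wp(z)-\wp(a)}.$$
The variety $\mathcal D$ is a surface. Requiring $a$ to be a torsion point of $C$ defines countably many curves in it. The torsion points of $\mathcal D$ are isolated points on these curves.

### 3.3 Uniform boundedness

We use the following consequence of the isogeny estimates [Ré18, Proposition 2.9]. An abelian variety $J$ of dimension $g$ over a number field $K$, with Faltings height $h_F(J)$, satisfies
$$|J(K)_{\rm tors}|\le c(g)\big([K:\mathbb Q]\max(1,h_F(J))\big)^{\kappa(g)}. \tag{7}$$

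**Theorem 3.4.** *Assume that all $\theta_i\le B$ and $q\theta\in\mathbb Z^n$. If an equation with exponents $\theta$ is defined over a number field of degree $d$ and $G$ is finite, then $|G|\le c\,q\,(d\log2q)^\kappa$. The constants $c$ and $\kappa$ depend only on $n$ and $B$.*

*Proof.* We may assume that $\overline G=\{w\mapsto\zeta w^{\pm1}\mid\zeta^N=1\}$. By (6), $g$ and $s$ are bounded. The marked curve $C$ and the form $\omega$ are defined over a field $K$ of degree at most $cd$.

Put $f=w^{2N}$. This is a rational function on $C$ of degree $2N\mu\le cN$. Its zeros and poles form the set $P$, and by (iii) its other ramification points lie in $Z$. At a point of $Z$, the value of $w$ is fixed by some map $w\mapsto\zeta/w$, so $f=1$ there. Thus Theorem 2.4 applies.

Let $J$ be the Jacobian of $C$. The Faltings height is bounded by a multiple of any ample height on the moduli space, so
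$$h_F(J)\le ch\le c(d\log2N)^{3g-1+s}.$$

Let $N_0$ be the order of the class of $qR$ in $J(K)$, and write $N_0qR=\operatorname{div}f_0$. The form $N_0q\,\omega-df_0/f_0$ is holomorphic with purely imaginary periods, hence zero. So $N\le qN_0$. Now (7) gives
$$N_0\le c\,\big(d\log(2qN_0)\big)^{\kappa'}.$$
Since $(\log2N_0)^{\kappa'}\le cN_0^{1/2}$, we conclude that $N_0\le c(d\log2q)^{2\kappa'}$. Finally, $|G|\le4qN_0$. ∎

Corollary A1 follows from Theorem 3.4 and Lemma 3.1. For fixed $\theta$ we also get $\epsilon>0$ such that a torsion point $x\in\mathcal D$ of order $N$ satisfies
$$[\mathbb Q(x):\mathbb Q]\ge N^{\epsilon}/c. \tag{8}$$

**Remark 3.5.** Let $C$ be hyperelliptic of genus $g$, with involution $\iota$. After a field extension of bounded degree, every point of its Jacobian is the class of $E-\iota E$ with $E$ effective of degree $g$. If this class has order $N>1$ and $\operatorname{div}f=N(E-\iota E)$, then $w=f^{1/N}$ comes from a second order equation. Its exponents lie in $\frac12\mathbb Z$, and their number and size are bounded in terms of $g$. In general this equation has apparent singularities. So Theorem A without that restriction would bound the torsion of hyperelliptic Jacobians uniformly.

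## 4 Periods

From now on $\theta$ is fixed, we work over $\mathbb C$, and $\mathcal D$ stands for the part of that variety belonging to one set $I$ and one labelling of the residues.

### 4.1 The period map

Consider the classes in $H^1(C\smallsetminus P,\mathbb Q(1))$ whose residue divisor is a multiple of $R$. They form a variation of mixed Hodge structure $V$ on $\mathcal D$, of geometric origin, with
$$0\to H\to V\to\mathbb Q(0)\to0,\qquad H=H^1(C,\mathbb Q(1)).$$
Let $\mathbb A\subseteq V$ be the affine subspace of classes with residue divisor $R$. After trivializing $V$ locally, we have the *period map*
$$\beta(x)=[\omega_x]\in\mathbb A_{\mathbb C}.$$
The torsion points are the points where $\beta$ is rational. The class $[\omega]$ is an algebraic section of the de Rham bundle, and $d\beta=\nabla[\omega]$ is algebraic too.

We have $\beta(x)\in F^0$. Let $b(x)$ be the unique point of $F^0\cap\mathbb A_{\mathbb R}$. It depends real analytically on $x$. If $\beta(x)$ is real, then $\beta(x)=b(x)$.

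The periods in $H^1(C\smallsetminus P,Z;\mathbb C)$ are local coordinates on a stratum of meromorphic differentials [BCGGM19]. For a path $\gamma$ between points of $Z$, the cycle $\gamma-\iota\gamma$ is closed and has period $2\int_\gamma\omega$. So on $\mathcal D$ the absolute periods determine the relative ones. Hence $\beta$ is locally a closed embedding.

**Definition 4.1.** An irreducible subvariety $X\subseteq\mathcal D$ is *special* if it has a smooth torsion point near which $\beta$ maps $X$ onto an open subset of an affine subspace defined over $\mathbb Q$. A subvariety of $\mathcal F(\theta)$ is *special* if it is the closure of the image of such an $X$.

Torsion points are clearly Zariski dense in a special subvariety. The surface of Example 3.3 is special.

### 4.2 Monodromy and functional transcendence

For an irreducible subvariety $Y\subseteq\mathcal D$, let $\mathbf G_Y$ be the identity component of the Zariski closure of the monodromy of $V$ on the smooth locus of $Y$. It is defined over $\mathbb Q$ and acts on $\mathbb A$ by affine maps. Let $L_Y\subseteq H$ be its subgroup of translations. We pass to finite étale covers to make the algebraic monodromy connected whenever this is convenient.

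**Lemma 4.2.** *The space $L_Y$ is a Hodge substructure of $H$ along $Y$. The image of $b$ in $\mathbb A_{\mathbb R}/L_{Y,\mathbb R}$ is constant along $Y$ and fixed by $\mathbf G_Y$.*

*Proof.* The group $\mathbf G_Y$ is normal in the generic Mumford–Tate group [An92, Theorem 1]. This gives the first claim.

The quotient $\mathbf G_Y/L_Y$ is the connected monodromy group of $H$, so it is semisimple. Hence the invariants of $V/L_Y$ map onto $\mathbb Q(0)$. By the theorem of the fixed part [SZ85], they form a constant mixed Hodge substructure. It contains a real element of $F^0$ that maps to $1$. By uniqueness, this element is the image of $b$. ∎

We need the Ax–Schanuel theorem for periods, due to Bakker and Tsimerman [BT22] (see also [BCFN21]). Let $\mathcal T$ be the Zariski closure of a horizontal leaf in the bundle of frames of the de Rham bundle over the smooth locus of $Y$. It is a $\mathbf G_Y$-torsor. The theorem states:

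*If an irreducible analytic germ $\widehat U$ in the leaf has Zariski dense image in $Y$, then its Zariski closure in $\mathcal T$ has dimension at least $\dim\widehat U+\dim\mathbf G_Y$.*

The next lemma adapts their application to strata of holomorphic differentials.

**Lemma 4.3.** *Let $U\subseteq\mathcal D$ be an irreducible analytic germ such that $\beta(U)$ has the same dimension as its Zariski closure $W$. Let $Y$ be the Zariski closure of $U$. Then, near a general point of $U$, the image $\beta(Y)$ is a branch of $\overline{\mathbf G_YW}$. In particular it is locally invariant under translation by $L_{Y,\mathbb C}$.*

*Proof.* Put $W'=\overline{\mathbf G_YW}$. Evaluating a frame on $[\omega]$ gives an equivariant morphism $\tilde\beta\colon\mathcal T\to\mathbb A_{\mathbb C}$, which restricts to $\beta$ on the leaf. The set $\tilde\beta^{-1}(W')$ is closed and invariant, and it contains the lift $\widehat U$ of $U$. So it is all of $\mathcal T$, and $\tilde\beta\colon\mathcal T\to W'$ is dominant.

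The fibres of $\tilde\beta$ have dimension $\dim\mathcal T-\dim W'$ over an invariant dense open subset of $W'$. This subset meets $W$. So the Zariski closure of $\widehat U$ has dimension at most
$$\dim W+\dim Y+\dim\mathbf G_Y-\dim W'.$$
As $\dim W=\dim U$, the Ax–Schanuel theorem gives $\dim Y\ge\dim W'$. Since $\beta$ embeds $Y$ locally into $W'$, the claim follows. ∎

## 5 Families with many algebraic members

In Sections 5.1 and 5.2, $X\subseteq\mathcal D$ is an irreducible subvariety in which the torsion points are Zariski dense. It is then defined over a number field.

### 5.1 Finding a linear direction

Call a rational subspace $L\subseteq H$ a *direction* of $X$ if, on some nonempty open subset of the smooth locus, $L$ is a Hodge substructure and $L_{\mathbb C}\subseteq d\beta(TX)$. A direction extends to a subvariation on a finite étale cover of the smooth locus, and the inclusion holds on all of this cover.

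**Proposition 5.1.** *If $\dim X>0$, then $X$ has a nonzero direction.*

*Proof.* Cover $\mathcal D(\mathbb C)$ by finitely many contractible semialgebraic open sets. The Gauss–Manin connection is regular with quasi-unipotent local monodromy. So on each of these charts $\beta$ is definable [BM23] and has moderate growth.

A *flat* is a pair $(x,L)$ such that $x\in X$, the point $\beta(x)$ is real, $L\subseteq H_{\mathbb R}$ is a nonzero subspace, and the germ of $\beta(x)+L$ lies in the image of the germ $(X,x)$. It is *maximal* if $L$ is maximal for the given $x$.

*Step 1. Let $S\subseteq\mathbb A_{\mathbb R}$ be a germ at $\beta(x)$ of a semialgebraic real analytic manifold of positive dimension, contained in the image of $(X,x)$. Then there is a flat $(x,L)$ with $S\subseteq\beta(x)+L$, where $L$ is a rational Hodge substructure at $x$.*

Apply Lemma 4.3 to the preimage $U$ of the complexification of $S$, and let $Y\subseteq X$ be its Zariski closure. On the preimage of $S$ we have $\beta=b$. By Lemma 4.2, $S$ lies in a translate of $L_{Y,\mathbb R}$, so $L_Y\ne0$. At general points of the preimage of $S$, Lemmas 4.2 and 4.3 give the claim with $L=L_{Y,\mathbb R}$. It follows at $x$ because the image of $(X,x)$ is a closed analytic germ and being a Hodge substructure is a closed condition.

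*Step 2. In each chart, only finitely many $L$ occur in maximal flats.*

These $L$ form a definable set. By Step 1 and maximality, each is rational, and is a Hodge substructure at the corresponding point. A countable definable set is finite. (This type of argument is familiar from [Ul14].)

*Step 3. The points that belong to a flat are Zariski dense in $X$.*

Let $X'\subsetneq X$ be closed. Choose a number field $K$ over which both $X$ and the Zariski closure of the algebraic points of $X'$ are defined. By Lemma 3.1, there are torsion points $x\in X\smallsetminus X'$ of arbitrarily large order $N$. By (8), such a point has at least $N^\epsilon/c$ conjugates over $K$, all in $X\smallsetminus X'$.

Their periods are rational with denominator dividing $N$. By Lemma 2.2, the conjugates have distance at least $N^{-c}$ from the boundary of a fixed compactification of $\mathcal D$. By moderate growth, their periods have multiplicative height at most $N^{c}$.

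Partition the charts into finitely many definable sets $\Omega_j$ on each of which $\beta$ is a homeomorphism onto its image. Put $\Theta_j=\beta(\Omega_j\cap X)\cap\mathbb A_{\mathbb R}$. The Pila–Wilkie theorem [PW06] says that, for any $\epsilon'>0$, all but $O(M^{\epsilon'})$ rational points of height at most $M$ in a definable set lie on connected semialgebraic subsets of positive dimension. So for large $N$, the period of some conjugate lies on a semialgebraic arc in some $\Theta_j$. Step 1, applied at a nearby analytic point of this arc, gives a flat at a point outside $X'$.

*Step 4. Conclusion.*

By Steps 2 and 3 there are a rational $L\neq0$ and a connected definable open subset $\Omega$ of the smooth locus of $X$, contained in one chart, with the following property. At a Zariski dense set of points $x\in\Omega$, the space $L$ is a Hodge substructure and $L_{\mathbb C}\subseteq d\beta(T_xX)$.

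The subset of $\Omega$ where $L$ is a Hodge substructure is analytic and definable, so it has finitely many components. It is a locus where the Jacobian carries a given rational endomorphism, so each component has the same dimension as its Zariski closure. By density, it is all of $\Omega$.

Hence $L$ extends to a subvariation on a finite cover of the smooth locus. There the condition $L_{\mathbb C}\subseteq d\beta(T_xX)$ is Zariski closed, because $d\beta$ is algebraic and injective. It holds on a dense set, and so everywhere. ∎

### 5.2 The induction

**Proposition 5.2.** *The variety $X$ is special, and its dimension is even.*

*Proof.* We show by induction on $\dim X$ that $\beta(X)$ is locally open in a rational affine subspace whose direction is a Hodge substructure of $H$. As $H$ has weight $-1$, this implies that the dimension is even. The case of a point is clear.

Let $\dim X>0$, and let $L\ne0$ be the sum of all directions of $X$. Replace $X$ by a finite étale cover of its smooth locus on which $L$ is defined and the algebraic monodromy is connected. The subbundle $d\beta^{-1}(L_{\mathbb C})$ is an algebraic foliation. The period map sends its leaves onto open subsets of translates of $L_{\mathbb C}$.

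*Step 1. The values of $\beta$ lie in the complex affine span of the values of $b$.*

The affine span of the values of $b$ on an open set is invariant under monodromy, by real analyticity. So it is invariant under translation by $L_X$. Modulo $L_X$, the section $b$ is flat by Lemma 4.2, hence algebraic by regularity. So $\beta-b$ is algebraic modulo $L_X$. It vanishes at the torsion points, and therefore identically.

*Step 2. The leaves of the foliation are algebraic.*

Choose $x\in X$ outside countably many proper real analytic subsets, so that the following hold.

(a) Every rational Hodge substructure at $x$ that lies in $d\beta(T_xX)$ is a direction.

(b) Every rational affine subspace containing $b(x)$ contains all nearby values of $b$.

Let $U$ be the germ of the leaf through $x$, and let $Y$ be its Zariski closure. Moving $x$ within $U$, we may assume that it is also general in the sense of Lemma 4.3. Lemmas 4.2 and 4.3 together with (a) give $L_Y\subseteq L$.

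The group $\mathbf G_Y$ acts on $\mathbb A/L$. Its fixed locus is a rational affine subspace, which contains the image of $b(x)$ by Lemma 4.2. By (b) and Step 1, its complexification contains the image of $\beta(x)$. So $\beta(x)+L_{\mathbb C}$ is stable under $\mathbf G_Y$. By Lemma 4.3, $\dim Y=\dim U$.

Thus the very general leaf is algebraic. After shrinking $X$, the leaves are the fibres of a smooth surjective morphism $\pi\colon X\to X''$ with connected fibres.

*Step 3. Passing to a transversal.*

Use the polarization to write $H=L\oplus L'$ as variations. Then $\mathbb A=\mathbb A/L'\times\mathbb A/L$, and we write $\beta=(\beta_1,\beta_2)$ accordingly. On each fibre of $\pi$, the map $\beta_1$ is a local isomorphism and $\beta_2$ is locally constant.

Choose a torsion point $x_0\in X$, and consider the locus through $x_0$ on which $\beta_1$ keeps its rational value. This locus is algebraic. Indeed, a multiple of $\beta_1$ is the logarithm of an algebraic section of the universal vector extension of an abelian scheme with rational homology $L$. The locus is a component of the set where this section is killed by a fixed integer. Call this component $X_0$.

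Near $x_0$, the variety $X_0$ is transversal to the fibres of $\pi$, of complementary dimension. So $X_0\to X''$ is dominant and generically finite.

Let $x\in X$ be a torsion point with $\pi(x)\in\pi(X_0)$. At any point of $X_0$ in the same fibre, $\beta_1$ is rational by construction, and $\beta_2$ is rational because it is rational at $x$. So that point is a torsion point. It follows that torsion points are Zariski dense in $X_0$.

The induction hypothesis applies to the closure of the image of $X_0$ in $\mathcal D$. Locally $\beta(X)=\beta(X_0)+L_{\mathbb C}$, which completes the induction. ∎

### 5.3 Proof of Theorem B

**Theorem 5.3.** *Let $\mathcal X\subseteq\mathcal F(\theta)_{\mathbb C}$ be irreducible of positive dimension. The equations with a basis of algebraic solutions are Zariski dense in $\mathcal X$ if and only if $\mathcal X$ is special. In this case $\dim\mathcal X$ is even.*

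*Proof.* A special subvariety has a dense set of such equations, by the remark after Definition 4.1.

Conversely, suppose that they are dense. By Lemma 3.1, all but finitely many of them are dihedral, and these lift to torsion points. There are only finitely many choices of $I$ and of the labelling. So for one such choice, some component $X\subseteq\mathcal D$ of the Zariski closure of the lifts dominates $\mathcal X$. By Proposition 5.2, $X$ is special of even dimension. The map $\mathcal D\to\mathcal F(\theta)$ has finite fibres, so $\dim\mathcal X=\dim X$. ∎

**Corollary 5.4.** *Let $\mathcal X\subseteq\mathcal F(\theta)_{\mathbb C}$ be any closed subvariety. With finitely many exceptions, the equations in $\mathcal X$ that have a basis of algebraic solutions lie in a finite union of special subvarieties of $\mathcal X$ of positive dimension.*

*Proof.* Apply Theorem 5.3 to the components of the Zariski closure of this set of equations. ∎
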